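\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\VV}{\mathbb V}
\newcommand{\Ql}{\overline{\QQ}_\ell}
\newcommand{\CV}{\mathcal V}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\br}{\mathbf r}
\newcommand{\ba}{\mathbf a}
\newcommand{\bH}{\mathbf H}
\newcommand{\oX}{\overline X}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

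\title{The exact range of the geometric Jacquet--Langlands correspondence for unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ and $X'$ be the Shimura varieties of two $n$-dimensional hermitian spaces over a CM field of degree $2d$, isometric at every finite place. Helm embedded the cohomology of $X'$ in that of $X$ when the two signatures differ in a particular way at two real places. We find all pairs of signatures for which there is a Hecke-equivariant embedding, with degrees measured from the middle.

A signature may be read as a weight of $\mathfrak{so}(2d)$. An embedding exists if and only if, up to Galois conjugation, the weight of $X$ lies in the convex hull of the Weyl orbit of the weight of $X'$. It can then be chosen to be split, to commute with the Hecke operators at all primes, and to exist for all finite coefficient systems of order prime to $n!$. For weights in a single orbit we obtain isomorphisms with arbitrary finite coefficients.

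The embeddings are assembled from correspondences in many different characteristics. The obstructions come from non-tempered endoscopic cusp forms.

\medskip\noindent
2020 MSC Classification: 11G18, 11F75

\section{Introduction}

If two unitary groups differ only at the real places, then one adelic group acts on the cohomology of both of their Shimura varieties, and we may ask whether one of these representations contains the other. A comparison of discrete spectra does not answer this. The cohomology has an Eisenstein part, which need not be semisimple, and with integral coefficients it has torsion.

Building on ideas of Serre and Ribet, Helm \cite{He} gave a positive answer in the following case. The CM field $F$ contains an imaginary quadratic field, whose embedding in $\CC$ fixes a CM type. The signature of $X'$ is obtained from that of $X$ by replacing two entries $a\ge b$ with $a+i$ and $b-i$. His main theorem is that a cycle in a suitable characteristic $p$ induces injections
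\begin{equation}\label{eq:helm}
H^{j+\dim X'}(X',\mathcal L_\xi)\longrightarrow H^{j+\dim X}(X,\mathcal L_\xi)
\end{equation}
on $\Ql$-cohomology, which commute with the Hecke operators away from $p$.

Such cycles were studied further by Tian and Xiao \cite{TX} and by Helm, Tian and Xiao \cite{HTX}. Xiao and Zhu \cite{XZ} placed them in a general framework, in which morphisms of vector bundles on the stack of unramified Langlands parameters at $p$ give maps between cohomology groups. Yu \cite{Yu} treated nontrivial coefficients, and van den Hove \cite{vdH} gave a motivic version allowing ramified groups. Van Hoften and Sempliner \cite{vHS} construct such maps with $\Ql$- or $\overline\FF_\ell$-coefficients and arbitrary level at $p$. They obtain direct summands after localizing at suitable parameters at $p$. Their results assume a conjecture on Igusa stacks, which they prove in a number of cases. These constructions work at one prime $p$ and give sufficient conditions for a transfer.

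Here we give a necessary and sufficient condition, for an arbitrary CM field and for the whole cohomology. To a signature $\br=(r_1,\dots,r_d)$ attach the weight
$$\mu(\br)=(r_1-n/2,\dots,r_d-n/2)$$
of the root system $D_d$. Its Weyl group $W$ permutes the coordinates and changes an even number of signs. Our main result (Theorem~\ref{thm:main}) is that \emph{Hecke-equivariant injections \eqref{eq:helm} exist for all $j$ and $\xi$ if and only if some Galois conjugate of $\mu(\br)$ lies in the convex hull of $W\mu(\br')$}. Here $\br,\br'$ are the signatures of $X,X'$. If the condition holds, there are split injections commuting with every Hecke operator, also with $\ZZ_\ell$ and $\ZZ/\ell^m$ coefficients for $\ell>n$. If it fails, there is no injection even for trivial $\xi$. We also determine when the two cohomologies are isomorphic, and in that case no prime is excluded (Corollary~\ref{cor:iso}). For example, permuting the signatures at the real places in any way leaves the integral cohomology groups unchanged.

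For $d=2$ the convex hull condition reads
$$|r_1-r_2|\le|r_1'-r_2'|,\qquad |r_1+r_2-n|\le|r_1'+r_2'-n|.$$
So for $n\ge6$ the cohomology in signature $(1,1)$ embeds in the cohomology in signature $(2,2)$, but not in that in signature $(1,3)$. Composites of Helm's maps always preserve $r_1+r_2$.

Each root of $D_d$ is realized by correspondences at a set of primes of positive density. These are Helm's correspondences, at primes that need not split, and they are instances of those of \cite{XZ}. For a single root and rational coefficients, the resulting splitting is the one that the formalism of \cite{XZ} attaches to $\bigwedge^{a+1}\otimes\bigwedge^{b-1}\subset\bigwedge^a\otimes\bigwedge^b$, and we do not claim it as new. Sections~\ref{sec:corr}--\ref{sec:grass} give a direct integral treatment, by reduction to Ginzburg's action of $\mathfrak{sl}_2$ on the cohomology of Grassmannians \cite{Gi}. We then let the prime tend to infinity and combine the roots. For the converse, Section~\ref{sec:endo} constructs cusp forms that detect each face of the convex hull. The appearance of $D_d$ is suggested by Howe's duality \cite{Ho} between $\mathrm O(n)$ and $\mathfrak{so}(2d)$ on $\bigwedge(\CC^n\otimes\CC^d)$, which is not used in the proofs.

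The construction of the embeddings uses no automorphic forms. The converse uses the endoscopic classification for unitary groups, in the form recalled in Section~\ref{sec:endo}. Our maps depend on choices, and we do not show that they come from an action of $\mathfrak{so}(2d)$. Some restriction on $\ell$ is unavoidable: Proposition~\ref{prop:small} shows that the splitting can fail at any prime dividing $n$. Thus the bound $\ell>n$ is sharp when $n$ is prime. We leave open the primes $\ell<n$ that do not divide $n$.

\section{Signatures, Shimura varieties and transfers}\label{sec:basic}

Fix $\overline\QQ\subset\CC$ and put $\Gamma=\operatorname{Gal}(\overline\QQ/\QQ)$. Let $F$ be a CM field whose maximal totally real subfield $F^+$ has degree $d$. Let $\Sigma=\Hom(F,\overline\QQ)$, and let $\Phi\subset\Sigma$ be a CM type. We trivialize all Tate twists.

By a \emph{space} we mean an $n$-dimensional $F$-vector space with a nondegenerate alternating $\QQ$-valued pairing for which the adjoint of $x\in F$ is $\bar x$. Fix a space $\CV$ and put $\VV=\CV\otimes\Af$. Let $G(\Af)$ be the group of $F$-linear similitudes of $\VV$ with multiplier in $\Af^\times$, and $G^1(\Af)$ the subgroup of isometries.

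A \emph{signature} is a tuple $\br=(r_\sigma)_{\sigma\in\Sigma}$ of nonnegative integers with $r_\sigma+r_{\bar\sigma}=n$. We often list only the entries indexed by $\Phi$. The signature of a space records the multiplicities of the embeddings of $F$ for an $F$-linear complex structure polarized by the pairing. We fix a totally imaginary $\delta\in F$ such that, writing pairings as $\operatorname{Tr}_{F/\QQ}(\delta\,[\,,])$, the hermitian form $[\,,]$ has signature $(r_\sigma,n-r_\sigma)$ at each $\sigma\in\Phi$.

Call $\br$ \emph{admissible} if some space $\CV_\br$ of signature $\br$ has $\CV_\br\otimes\Af$ isometric to $\VV$. By Landherr's theorem, this holds exactly when $\sum_\Phi r_\sigma$ has the same parity as for $\CV$, and $\CV_\br$ is then unique. We fix such an isometry for each admissible $\br$.

Let $(\varepsilon_\sigma)_{\sigma\in\Phi}$ be the standard basis of $\RR^\Phi$, and put $\varepsilon_{\bar\sigma}=-\varepsilon_\sigma$. The \emph{weight} of $\br$ is
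$$\mu(\br)=\sum_{\sigma\in\Phi}(r_\sigma-n/2)\,\varepsilon_\sigma .$$
The roots of $D_d$ are the vectors $\varepsilon_\alpha-\varepsilon_\beta$ with $\alpha,\beta\in\Sigma$ and $\beta\ne\alpha,\bar\alpha$. The inner product of such a root with $\mu(\br)$ is $r_\alpha-r_\beta$. Let $W$ be the Weyl group; it is trivial if $d=1$. The group $\Gamma$ acts on signatures by $(\gamma\br)_{\gamma\sigma}=r_\sigma$, and so acts on weights by signed permutations.

\begin{definition}
We write $\mu\preceq\mu'$ if $\mu-\mu'$ is an integer vector with even sum and $\mu$ lies in the convex hull of $W\mu'$.
\end{definition}

The first condition is automatic for the weights of two admissible signatures. Let $S_j(\mu)$ be the sum of the $j$ largest of the $|\mu_\sigma|$, and let
$$T_\pm(\mu)=\max\Big\{\sum_\Phi s_\sigma\mu_\sigma : s_\sigma\in\{1,-1\},\ \prod_\Phi s_\sigma=\pm1\Big\}.$$
These functions are subadditive, convex and $W$-invariant. On the dominant chamber they include positive multiples of all the fundamental weights. Hence $\mu$ is in the convex hull of $W\mu'$ if and only if
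\begin{equation}\label{eq:ineq}
S_j(\mu)\le S_j(\mu')\quad(1\le j\le d),\qquad T_\pm(\mu)\le T_\pm(\mu').
\end{equation}

\begin{lemma}\label{lem:chain}
Let $\br,\br'$ be admissible, with $\mu(\br)\preceq\mu(\br')$. One can pass from $\mu(\br')$ to $\mu(\br)$, through weights of admissible signatures, by reflections in roots and by steps $\nu\mapsto\nu-\vartheta$, where $\vartheta$ is a root with $(\nu,\vartheta)\ge1$.
\end{lemma}

\begin{proof}
Both kinds of step preserve the coset of the root lattice. They also preserve the cube $[-n/2,n/2]^\Phi$, since $\nu-\vartheta$ lies between $\nu$ and its reflection. We may assume that $d\ge2$ and that $\mu=\mu(\br)$ and $\nu=\mu(\br')$ are dominant. Then $\nu-\mu$ is a sum of simple roots. If it is nonzero, one of the summands $\vartheta$ has $(\nu-\mu,\vartheta)>0$. As $\mu$ is dominant, $(\nu,\vartheta)\ge1$. Replace $\nu$ by $\nu-\vartheta$ and induct on the number of summands.
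\end{proof}

A \emph{level} is a compact open subgroup $U\subset G(\Af)$ that preserves some $\hat\OO_F$-lattice $T\subset\VV$ and acts trivially on $T/mT$ for some $m\ge3$. Let $X_{\br,U}$ be the moduli space over $\overline\QQ$ of triples $(A,\lambda,\rho)$, where:
\begin{enumerate}
\item $A$ is an abelian scheme up to isogeny with an action of $F$, and the $\sigma$-part of its Lie algebra has rank $r_\sigma$;
\item $\lambda$ is a polarization up to $\QQ_{>0}$ that induces conjugation on $F$;
\item $\rho$ is a $U$-orbit of $F$-linear similitudes from $\VV$ to the adelic Tate module of $A$.
\end{enumerate}
For admissible $\br$ this is a smooth variety of dimension $N(\br)=\sum_\Phi r_\sigma(n-r_\sigma)$. It is a finite union of copies of the Shimura variety of the similitude group of $\CV_\br$ \cite[\S\S5, 8]{Ko}.

A finite abelian group $M$ with a continuous action of $U$ defines a local system on $X_{\br,U}$. We put
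$$\bH^j_\br(U,M)=H^{j+N(\br)}(X_{\br,U},M).$$

\begin{definition}
A \emph{transfer} from $\br'$ to $\br$ is a family of homomorphisms $\bH^j_{\br'}(U,M)\to\bH^j_\br(U,M)$, for all $j$, $U$ and $M$. It is required to be natural in $M$, and to commute with restriction and corestriction between levels and with conjugation by $G(\Af)$.
\end{definition}

For example, $\gamma\in\Gamma$ identifies the towers of schemes $X_\br$ and $X_{\gamma\br}$, and so gives an invertible transfer.

By passage to the limit, a transfer induces maps on cohomology with coefficients in $\ZZ_\ell$-lattices. For an algebraic representation $\xi$ of $G$ over $\Ql$, it therefore induces a $G(\Af)$-equivariant map between the spaces
$$\bH^j_\br(\xi)=\varinjlim_U H^{j+N(\br)}(X_{\br,U},\mathcal L_\xi).$$
Naturality in $M$ shows that this map does not depend on a choice of lattice.

\section{Dieudonn\'e modules and correspondences}\label{sec:corr}

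Fix a root $\varepsilon_\alpha-\varepsilon_\beta$ and an admissible signature, and put $c=r_\alpha+r_\beta$. Let $\br(a)$ be the signature with entries $a$ and $c-a$ at $\alpha$ and $\beta$, and with the given entries away from $\alpha,\beta,\bar\alpha,\bar\beta$. It is admissible whenever $a$ and $c-a$ lie in $[0,n]$. For other $a$, the spaces below are taken to be empty. Put $N_a=N(\br(a))$.

Fix an $\hat\OO_F$-lattice in $\VV$. Let $p$ be an odd prime, unramified in $F$, at which this lattice is self-dual, with stabilizer $K_p$. An embedding $\overline\QQ\to\overline\QQ_p$ identifies $\Sigma$ with the set of maps from $\OO_F$ to the Witt vectors of $\overline\FF_p$. Frobenius then acts on $\Sigma$ by a permutation $\varphi$ commuting with conjugation. We require that
$$\varphi\alpha=\beta .$$
As $\Gamma$ is transitive on $\Sigma$, Chebotarev's theorem gives an infinite set $\mathcal P$ of primes with such an embedding. We fix one embedding for each $p\in\mathcal P$.

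Say that $(U,M)$ is \emph{prime to $p$} if $U=K_pU^p$, the group $K_p$ acts trivially on $M$, and $p$ divides neither $|M|$ nor the integer $m$ in the definition of a level. Every pair is prime to almost all $p$. For such a pair, $X_{\br(a),U}$ has Kottwitz's smooth integral model \cite[\S5]{Ko}. This model is the complement of a relative normal crossings divisor in a smooth proper space \cite[Theorem 6.4.1.1]{Lan}. The sheaf $M$ is tame along this divisor by Abhyankar's lemma. So specialization identifies the compactly supported cohomology of $M$ on the geometric special and generic fibers \cite[XIII, 2.1.11]{SGA}. Write $\oX_a$ for the perfection of the geometric special fiber. Perfection does not change \'etale cohomology.

Let $R$ be a perfect $\overline\FF_p$-algebra and $(A,\lambda,\rho)\in\oX_a(R)$. By a theorem of Gabber \cite[Theorem D]{Lau}, $p$-divisible groups over $R$ are equivalent to Dieudonn\'e modules that are finite projective over the Witt ring of $R$. Let $D=\bigoplus_\sigma D_\sigma$ be the covariant module of $A$, with operators $\mathsf F$ and $\mathsf V$. The $\sigma$-part of the Lie algebra is $D_\sigma/\mathsf VD_{\varphi\sigma}$. In $D_\beta[1/p]$ we have three lattices
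$$L_0=\mathsf V^{-1}D_\alpha\ \supset\ L_1=D_\beta\ \supset\ L_2=\mathsf VD_{\varphi\beta}.$$
Say that a submodule $L$ between $L_2$ and $L_0$ has \emph{type $a'$} if $L_0/L$ and $L/L_2$ are killed by $p$ and are projective over $R$ of ranks $a'$ and $c-a'$. Thus $L_1$ has type $a$.

\begin{lemma}\label{lem:modify}
A submodule $L$ of type $a'$ determines a point of $\oX_{a'}(R)$, with a $p$-power quasi-isogeny to $A$ respecting all structures, whose three lattices are $L_0\supset L\supset L_2$. Applying this construction to the new point and to $L_1$ returns $(A,\lambda,\rho)$.
\end{lemma}

\begin{proof}
Lifting a complement to $L/pL_0$ in $L_0/pL_0$ shows that $L$ is finite projective. Define $D'$ by replacing $D_\beta$ with $L$, and $D_{\bar\beta}$ with the dual of $L$ under the polarization. Since $\beta\ne\alpha,\bar\alpha$, neither $\alpha$ nor $\varphi\beta$ lies in $\{\beta,\bar\beta\}$. Hence $L_0$ and $L_2$ are unchanged.

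The conditions on $L$ say that $pD'_\sigma\subset\mathsf VD'_{\varphi\sigma}\subset D'_\sigma$ for $\sigma=\alpha,\beta$. The same inclusions follow for $\bar\alpha,\bar\beta$ by duality, and nothing changes for other $\sigma$. So $D'$ is a self-dual Dieudonn\'e module with $\OO_F$-action, of signature $\br(a')$. It defines an abelian scheme quasi-isogenous to $A$, to which we carry $\lambda$ and $\rho$. Self-duality makes the polarization prime to $p$. The last assertion is clear from the construction.
\end{proof}

On $\oX_a$ we have vector bundles $\CE=L_0/L_1$ and $\CF=L_1/L_2$, of ranks $a$ and $b=c-a$. Multiplication by $p$ gives a map $\theta:\CE\to\CF$. For $i\ge1$, let $Z$ parametrize a point of $\oX_a$ together with a submodule $L_1'\subset L_1$ of type $a+i$. By Lemma~\ref{lem:modify}, $Z$ equally parametrizes a point of $\oX_{a+i}$ together with a larger submodule of type $a$. We obtain a diagram
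$$\oX_a\xleftarrow{\ q\ }Z\xrightarrow{\ q'\ }\oX_{a+i}$$
and an identification $q^*M=q'^*M$. Put $\CN=L_1/L_1'$, and mark objects on $\oX_{a+i}$ with a prime. The definition of type gives two descriptions of $Z$, up to perfection.
\begin{enumerate}
\item[(Z1)] In the Grassmann bundle of rank $i$ quotients $\CN$ of $\CF$ over $\oX_a$, it is the zero locus of the section of $\Hom(\CE,\CN)$ induced by $\theta$.
\item[(Z2)] In the Grassmann bundle of rank $i$ subbundles $\CN$ of $\CE'$ over $\oX_{a+i}$, it is the zero locus of the section of $\Hom(\CN,\CF')$ induced by $\theta'$.
\end{enumerate}
The two vanishing conditions express $pL_0\subset L_1'$ and $pL_1\subset L_2$ respectively.

\section{Cohomology}\label{sec:coh}

Let $\Lambda=\ZZ/|M|$. Suppose that $\iota:Z\to\mathbb G$ is the zero locus of a section of a rank $e$ bundle on a Grassmann bundle $\mathbb G\to X$ of relative dimension $g$. Let $q:Z\to X$ be the projection. Pulling back the Thom class along the section gives an element of $H^{2e}_Z(\mathbb G,\Lambda)$, that is, a map $\iota_*\Lambda\to\Lambda[2e]$. Composing with the trace of $\mathbb G\to X$ and tensoring with $M$, we get
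\begin{equation}\label{eq:push}
Rq_*q^*M\longrightarrow M[2e-2g].
\end{equation}
No transversality is needed, and the construction commutes with any base change on $X$. We write $q_*$ for the induced map on $H^*_c$.

In (Z1) we have $2e-2g=2i(a-b+i)=N_a-N_{a+i}$, and in (Z2) we have the negative of this number. So we can define operators on $\bigoplus_aH_c^{j+N_a}(\oX_a,M)$ by
$$e^{(i)}=(-1)^{ia}\,q'_*q^*,\qquad f^{(i)}=(-1)^{i(b-i)}\,q_*q'^*.$$
The first goes from the summand $a$ to the summand $a+i$, and the second goes back. We give the summand $a$ the weight $h=2a-c$, and put $e^{(0)}=f^{(0)}=1$.

These operators are natural in $M$, and they commute with conjugation by elements whose $p$-component lies in $K_p$. A change of level away from $p$ pulls back the whole construction along finite \'etale covers. Hence the operators also commute with restriction and corestriction.

Consider noncommutative polynomials in the $e^{(i)}$ and $f^{(i)}$ with integer coefficients. They act on representations of $\mathfrak{sl}_2(\QQ)$ through $e^i/i!$ and $f^i/i!$. Call such a polynomial a \emph{relation in weight $h$} if its monomials preserve weights and it kills the weight $h$ space of every irreducible representation of highest weight at most $n$.

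\begin{proposition}\label{prop:nil}
Let $\kappa=(n+1)^3$. If $\mathcal R$ is a relation in weight $2a-c$, then $\mathcal R^\kappa=0$ on $H^*_c(\oX_a,M)$.
\end{proposition}

We prove this in the next section. Granting it, we obtain the embeddings.

\begin{theorem}\label{thm:exist}
Let $\br$ and $\br'$ be admissible.
\begin{enumerate}
\item If $\mu(\br)\in W\mu(\br')$, there is an invertible transfer from $\br'$ to $\br$.
\item If $\mu(\br)\preceq\mu(\br')$, there are transfers $\su$ from $\br'$ to $\br$ and $\sv$ from $\br$ to $\br'$ with $\sv\su=C$, where $C$ is a positive integer with no prime factor greater than $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:chain} we may take $\br'=\br(a)$, of weight $h=2a-c$. In (1) we may take $\br=\br(c-a)$, and in (2) we may take $h\ge1$ and $\br=\br(a-1)$. We first fix $p\in\mathcal P$ and work with compact supports.

For (1), put
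$$w=\sum_{i-j+k=-h}(-1)^je^{(i)}f^{(j)}e^{(k)},\qquad
w'=\sum_{i-j+k=h}(-1)^{i+k}e^{(i)}f^{(j)}e^{(k)},$$
with $0\le i,j,k\le n$. In a representation of $\mathfrak{sl}_2$, the element $\exp(e)\exp(-f)\exp(e)$ exchanges the weights $h$ and $-h$. The polynomials $w$ and $w'$ are the corresponding components of this element and of its inverse. So $w'w-1$ and $ww'-1$ are relations in weights $h$ and $-h$. By Proposition~\ref{prop:nil}, $w$ is an isomorphism from the summand $a$ to the summand $c-a$.

For (2), write $e=e^{(1)}$ and $f=f^{(1)}$. In the irreducible representation of highest weight $\nu$, where $h\le\nu\le n$ and $\nu\equiv h\pmod 2$, the operator $ef$ acts in weight $h$ by
$$\frac{\nu+h}{2}\cdot\frac{\nu-h+2}{2}.$$
Both factors are integers between $1$ and $n$. Let $\Pi$ be the monic polynomial with these numbers as roots. Then $\Pi(ef)^\kappa=0$ on the summand $a$. Hence $g(ef)\,e\circ f=C$ there, where $C=|\Pi(0)|^\kappa$ and $g$ is a polynomial with integer coefficients. Note that $C$ does not depend on $p$, $U$ or $M$.

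Now specialize to characteristic zero. The Pontryagin dual of $\bH^j_\br(U,M)$ is $H_c^{-j+N(\br)}(X_{\br,U},M^\vee)$, and duality exchanges restriction with corestriction. In (1), let $\su_p$ and $\sv_p$ be the transposes of $w^{-1}$ and $w$. In (2), let them be the transposes of $g(ef)e$ and $f$. These maps have all the required properties, but only for pairs $(U,M)$ prime to $p$ and for conjugation by elements with $p$-component in $K_p$.

Choose a nonprincipal ultrafilter on $\mathcal P$. For fixed $(j,U,M)$, the pair $(\su_p,\sv_p)$ is defined for almost all $p$. It lies in a finite set, because the cohomology groups are finite. Let $(\su,\sv)$ be the value that it takes on a member of the ultrafilter. Each identity required of $\su$ and $\sv$ involves finitely many levels, modules and elements of $G(\Af)$. It therefore holds for almost all $p$, and so holds in the limit.
\end{proof}

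\section{A computation on Grassmannians}\label{sec:grass}

We prove Proposition~\ref{prop:nil} by cutting the spaces $\oX_a$ into families of Grassmannians over common bases.

Let $\oX_{a,t}\subset\oX_a$ be the locus where $\theta$ has rank $t$. At a geometric point put
$$L^-=pL_0+L_2,\qquad L^+=L_0\cap p^{-1}L_2 .$$
The image of $\theta$ is $L^-/L_2$ and its kernel is $L^+/L_1$. In particular $t$ depends only on $L_0$ and $L_2$. So $q^{-1}(\oX_{a,t})=q'^{-1}(\oX_{a+i,t})$.

Put $B_t=\oX_{t,t}$. On $\oX_{a,t}$ the map $\theta$ has constant rank, so $L^+$ is a submodule of type $t$. Lemma~\ref{lem:modify} then gives a morphism $\varpi_a:\oX_{a,t}\to B_t$, and $\varpi_aq=\varpi_{a+i}q'$. By (Z1), $\varpi_a$ is the perfection of the Grassmann bundle of subspaces $S=L_1/L^-$ of dimension $b-t$ in
$$P=L^+/L^-.$$
The bundle $P$ on $B_t$ has rank $m=c-2t$. We have $m\le n$, because $P$ is a quotient of $L^+/pL^+$.

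Our operators come from the sheaf maps \eqref{eq:push} and from adjunction maps. So they act on the compactly supported cohomology of locally closed unions of strata, compatibly with the excision sequences. On the stratum $t$ they are induced by morphisms between the complexes $R\varpi_{a*}M[N_a]$ on $B_t$.

\begin{lemma}\label{lem:stalk}
A relation in weight $2a-c$ acts as zero on the cohomology sheaves of $R\varpi_{a*}M$.
\end{lemma}

\begin{proof}
By proper base change we may work over a closed point of $B_t$, where $M$ is constant. Up to perfection, the fiber of $\oX_{a,t}$ is $\Gr(b-t,P)$. The fiber of $Z$ is the variety of flags $S'\subset S\subset P$, with $\CN=S/S'$. Put $Q=P/S$.

The constant modules $L_0/L^-$ and $L^+/L_2$ are killed by $p$. Split off $P$ from each of them. This gives decompositions $\CE=Q\oplus\OO^t$ and $\CF=S\oplus\OO^t$, in which $\theta$ is zero on $Q$ and the identity on $\OO^t$. The section in (Z1) therefore has zero component in $\Hom(Q,\CN)$, and its other component cuts out the flag variety transversally. So $q_*$ is multiplication by the Euler class of $\Hom(Q,\CN)$, followed by the usual pushforward along the smooth map that forgets $S'$. This map has relative tangent bundle $\Hom(S',\CN)$. In the same way, $q'_*$ is multiplication by the Euler class of $\Hom(\CN,S')$, followed by pushforward along a smooth map with relative tangent bundle $\Hom(\CN,Q)$.

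These formulas define operators on the free abelian group $\mathsf A=\bigoplus_kA^*(\Gr(k,P))$, and the stalks are the summands of $\mathsf A\otimes M$. They also define operators on Chow groups equivariant for a maximal torus of $\mathrm{GL}(P)$. The equivariant groups surject onto $\mathsf A$. Let $y_1,\dots,y_m$ be the weights of the torus on $P$. An equivariant class $\eta$ is determined by its values $\eta(I)$ at the fixed points, which are indexed by subsets $I\subset\{1,\dots,m\}$. Put $\Delta(I,J)=\prod_{u\in I,v\in J}(y_u-y_v)$.

For $I'\subset I$ with $K=I\setminus I'$ of size $i$, let $J$ be the complement of $I$. The localization formula gives
$$(q_*q'^*\eta)(I)=\sum_{I'}\frac{\Delta(K,J)}{\Delta(K,I')}\,\eta(I'),\qquad
(q'_*q^*\eta)(I')=\sum_{I}\frac{\Delta(I',K)}{\Delta(J,K)}\,\eta(I).$$
Substitute $\eta(I)=(-1)^{t|I|}\Delta(I,I^c)\,z(I)$. We have
$$\Delta(I,I^c)=\Delta(I',J)\Delta(K,J),\qquad\Delta(I',I'^c)=\Delta(I',K)\Delta(I',J).$$
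So the coefficients in the two sums become $(-1)^{i(t+|I'|)}=(-1)^{i(b-i)}$ and $(-1)^{i(t+|J|)}=(-1)^{ia}$. These cancel the signs in the definition of our operators, leaving
$$(f^{(i)}z)(I)=\sum_{I'\subset I}z(I'),\qquad(e^{(i)}z)(I')=\sum_{I\supset I'}z(I).$$
Thus $e^i=i!\,e^{(i)}$ and $f^i=i!\,f^{(i)}$, and $ef-fe$ acts on $k$-element subsets by $m-2k$. For $k=b-t$ this number is $2a-c$.

These identities descend to $\mathsf A$. Hence $\mathsf A$ is a lattice in a representation of $\mathfrak{sl}_2(\QQ)$ whose weights are at most $m\le n$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nil}]
The complex $R\varpi_{a*}M$ has at most $(n+1)^2$ nonzero cohomology sheaves. By Lemma~\ref{lem:stalk} and the Leray spectral sequence, $\mathcal R^{(n+1)^2}$ kills $H_c^*(\oX_{a,t},M)$. There are at most $n+1$ strata, so the excision sequences give $\mathcal R^\kappa=0$.
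\end{proof}

\section{Endoscopic cusp forms}\label{sec:endo}

We turn to the obstructions. Fix an isomorphism $\Ql\cong\CC$; in this section all cohomology has coefficients in this field. For admissible $\br$, let $H_\br$ be the unitary group of $\CV_\br$ over $F^+$. Its group of finite adelic points is $G^1(\Af)$. Let $Y_\br$ be its tower of locally symmetric spaces. The cohomology of a tower means the direct limit over all levels.

\begin{lemma}\label{lem:components}
The irreducible $G^1(\Af)$-subquotients of $H^j(X_\br)$ are those of the spaces $H^j(Y_{\gamma\br})$, for the $\gamma\in\Gamma$ such that $\gamma\br$ is admissible.
\end{lemma}

\begin{proof}
After a unique rational rescaling of $\lambda$, the multiplier of $\rho$ is a generator $\zeta$ of $\hat\ZZ(1)$. At level $U$ it is defined modulo the multipliers of $U$, and it is locally constant. Fixing $\zeta$ thus gives a $G^1(\Af)$-stable tower $X^\zeta_\br$ of open and closed subvarieties. For the generator $\zeta_0$ given by $2\pi i$, complex uniformization and Landherr's theorem show that this tower is $Y_\br$ if $\br$ is admissible, and is empty otherwise. The group $\Gamma$ is transitive on generators, and $\gamma$ identifies $X_\br^\zeta$ with $X_{\gamma\br}^{\gamma\zeta}$.

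It follows that $H^j(X_\br)$ surjects onto each $H^j(Y_{\gamma\br})$, and embeds in a product of copies of them. Let $\mathsf M$ be the direct sum of these finitely many admissible representations. Suppose that $\pi$ is an irreducible subquotient of $H^j(X_\br)$, and choose a compact open $K\subset G^1(\Af)$ with $\pi^K\ne0$. Then $\pi^K$ is a simple module over the image of the Hecke algebra in $\operatorname{End}(\mathsf M^K)$. This algebra is finite-dimensional and acts faithfully on $\mathsf M^K$, so $\pi^K$ is a subquotient of $\mathsf M^K$.
\end{proof}

Fix an integer $k$ with $0\le k\le n/2$, and put $s=n-k$. Let $n_i=2$ for $1\le i\le k$, and $n_i=1$ for $k<i\le s$.

\begin{definition}
A \emph{$k$-array} is a matrix of integers $\ba=(a_{i,\sigma})$, with $1\le i\le s$ and $\sigma\in\Phi$, such that $0\le a_{i,\sigma}\le n_i$. Its \emph{signature} is given by $r_\sigma=\sum_ia_{i,\sigma}$. The \emph{parity} of its $i$th row is $\sum_\sigma a_{i,\sigma}$ modulo $2$. Its \emph{defect} $x(\ba)$ is the number of entries equal to $1$ in the first $k$ rows.
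\end{definition}

Regard the groups $H_\br$ as pure inner twists of one quasi-split group, with one global Whittaker datum. At finite places these twists do not depend on $\br$. Choose a finite set $S$ of places of $F^+$, containing the real places and those of small residue characteristic, outside which all these data are unramified. We require $S$ to contain three finite places $v_1,v_2,v_3$ that do not split in $F$.

Let $\omega_{F/F^+}$ be the quadratic character of $F/F^+$. Choose unitary Hecke characters $\chi_1,\dots,\chi_s$ of $F$ such that:
\begin{enumerate}
\item $\chi_i$ restricts to $\omega_{F/F^+}^{\,n-n_i}$ on the ideles of $F^+$;
\item at each $\sigma\in\Phi$ it is $z\mapsto(z/|z|)^{n-2(n_1+\dots+n_{i-1})-n_i}$;
\item the $\chi_{i,v}$ are pairwise distinct at each finite nonsplit $v\in S$, and unramified at each nonsplit $v\notin S$.
\end{enumerate}
Such characters exist. Indeed, those satisfying (1) form a torsor under the automorphic characters of $\mathrm U(1)$. The compact group $\prod_{v\text{ nonsplit}}\mathrm U(1)(F^+_v)$ embeds in the automorphic quotient of $\mathrm U(1)$, so each of its characters extends. Enlarge $S$ by the split places where some $\chi_i$ ramifies.

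Consider the discrete Arthur parameter
$$\psi=\chi_1[n_1]\boxplus\dots\boxplus\chi_s[n_s].$$
It has the infinitesimal character of the trivial representation. Its component group $\mathcal S$ is $(\ZZ/2)^s$, with basis $z_1,\dots,z_s$ and central element $z=\prod z_i$. At every nonsplit $v\in S$ the local component group is again $\mathcal S$. At such a place, call a character of $\mathcal S$ \emph{relevant} if its value on $z$ is the sign of the local pure inner twist. These signs have product $1$. Each member of a local packet is labelled by a relevant character. At split places the packet is one irreducible representation, with trivial label. We use the following results.

\begin{enumerate}
\item[(A1)] \emph{Real places} \cite{AJ,AMR,MR2}. The packet of $\psi_\sigma$ on $\mathrm U(r,n-r)$ consists of the cohomological representations $A_{\mathfrak q}$ with Levi subgroups $\prod_i\mathrm U(a_i,n_i-a_i)$, where $\sum a_i=r$. The label takes $z_i$ to $c_{i,\sigma}(-1)^{a_i}$, with a sign $c_{i,\sigma}$ independent of $r$ and of $(a_i)$. By \cite{VZ}, the lowest degree in which $A_{\mathfrak q}$ has $(\mathfrak g,K)$-cohomology is $r(n-r)-\sum a_i(n_i-a_i)$.

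\item[(A2)] \emph{Finite nonsplit $v\in S$} \cite[\S\S3--4]{MR1}. Exchanging the two copies of $\mathrm{SL}_2$ turns $\psi_v$ into a discrete $L$-parameter $\phi_v$. The packet of $\psi_v$ consists of the Aubert duals of the members of the packet of $\phi_v$. For each of these two packets, the labelling is a bijection onto the relevant characters.

\item[(A3)] \emph{Cuspidal support} \cite{Moe}, \cite[\S3.4]{MR1}. Take the member of the packet of $\phi_v$ with label $\epsilon$. Its cuspidal support consists of the characters $\chi_{i,v}|\cdot|^{1/2}$ of $\mathrm{GL}_1$, for those $i\le k$ with $\epsilon(z_i)=1$, and a supercuspidal representation of a unitary group. Aubert duality preserves cuspidal support.

\item[(A4)] \emph{Multiplicity formula} \cite[\S2.3, the theorem and its proof]{MR1}. Consider the part of the discrete spectrum of $H_\br$ that is unramified outside $S$, with the Satake parameters of $\psi$. It is the sum of the tensor products of members of the local packets whose labels have product $\epsilon_\psi$. Here Arthur's character $\epsilon_\psi$ depends only on $\psi$, and $\epsilon_\psi(z)=1$.
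\end{enumerate}
These results rest on \cite{Mok,KMSW}. The inputs left open in those works, in the cases needed here, are supplied by \cite{AG} and by the recent preprint \cite{HD}.

\begin{proposition}\label{prop:forms}
Suppose $s\ge2$. Let $\ba'$ be a $k$-array with admissible signature $\br'$ and defect $x'$. There is an irreducible representation $\pi_f$ of $G^1(\Af)$ with the following properties.
\begin{enumerate}
\item It occurs in $H^{N(\br')-x'}(Y_{\br'})$.
\item If $\br$ is admissible and $\pi_f$ is a subquotient of $H^{N(\br)-x'}(Y_\br)$, then some $k$-array of signature $\br$ has the same row parities as $\ba'$ and has defect at least $x'$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (A1), the members of the archimedean packet for $H_\br$ correspond to the $k$-arrays $\ba$ of signature $\br$. The member $\pi_\ba$ first has cohomology in degree $N(\br)-x(\ba)$. Two arrays give the same product of archimedean labels exactly when they have the same row parities.

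For $j=1,2$, choose a member of the packet of $\phi_{v_j}$ whose label is $-1$ on every $z_i$ with $i\ne j$. This is possible, since the value on $z_j$ can be chosen to make the label relevant. Let $\pi_{v_j}$ be its Aubert dual. At the other finite places of $S$, except $v_3$, choose any member of the packet. Outside $S$ take the unramified member. Finally, choose $\pi_{v_3}$ so that the product of all the labels, including those of $\pi_{\ba'}$, is $\epsilon_\psi$. The required label is relevant, by the product formula. This defines $\pi_f$, and $\pi_{\ba'}\otimes\pi_f$ is discrete by (A4).

We claim that $\pi_f$ is not a subquotient of a representation induced from the finite part of a cuspidal automorphic representation $\tau$ of a proper Levi subgroup of any $H_\br$. Suppose that it is. By (A3) at $v_1$ and $v_2$, the Levi subgroup must be $\mathrm{GL}_1\times\mathrm U(n-2)$. Moreover $\tau=\omega\otimes\tau_0$, with
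$$\omega_{v_j}=\chi_{j,v_j}|\cdot|^{\pm1/2}\qquad(j=1,2).$$
The representation $\tau_0$ has an isobaric weak base change \cite[Theorem 2.1]{CZ}. Comparing Satake parameters and applying \cite{JS}, we find that $\omega$ is a twist of a single $\chi_i$ by a real power of $|\cdot|$. The place $v_1$ forces $i=1$, and $v_2$ forces $i=2$. This proves the claim.

By the claim, a discrete representation with finite part $\pi_f$ is cuspidal. This gives (1). By \cite{Fr,FS}, $H^*(Y_\br)$ is the sum of the cuspidal cohomology and of a part whose irreducible subquotients are all of the kind just excluded. So in (2) there is a cuspidal representation $\pi_\infty\otimes\pi_f$ of $H_\br$ with cohomology in degree $N(\br)-x'$. By (A4), $\pi_\infty=\pi_\ba$ for an array $\ba$ satisfying the condition on labels, and $x(\ba)\ge x'$. The labels at the finite places are determined by $\pi_f$, by (A2). Hence $\ba$ and $\ba'$ have the same row parities.
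\end{proof}

\section{Jacquet--Langlands correspondences}\label{sec:JL}

We can now show that Theorem~\ref{thm:exist} reaches every pair of signatures for which an embedding is possible.

\begin{theorem}\label{thm:main}
Let $F$ be any CM field, let $\br$ and $\br'$ be admissible signatures, and let $\ell$ be any prime. The following are equivalent.
\begin{enumerate}
\item $\mu(\gamma\br)\preceq\mu(\br')$ for some $\gamma\in\Gamma$.
\item There are transfers $\su$ from $\br'$ to $\br$ and $\sv$ from $\br$ to $\br'$ such that $\sv\su$ is a positive integer with no prime factor greater than $n$.
\item For all $j$ and $\xi$, the $G(\Af)$-module $\bH^j_{\br'}(\xi)$ is isomorphic to a direct summand of $\bH^j_\br(\xi)$.
\item For all $j$, every irreducible $G^1(\Af)$-subquotient of $\bH^j_{\br'}(\Ql)$ is a subquotient of $\bH^j_\br(\Ql)$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (1) holds, then $\gamma\br$ is admissible, and Theorem~\ref{thm:exist} together with Galois conjugation gives (2). The implications from (2) to (3) and from (3) to (4) are immediate. Assume (4).

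We first note that for every $k$-array $\ba'$ of signature $\br'$ there are $\gamma\in\Gamma$ and a $k$-array $\ba$, of admissible signature $\gamma\br$, such that
\begin{equation}\label{eq:test}
x(\ba)\ge x(\ba'),\quad\text{and $\ba$, $\ba'$ have the same parities in the rows $i>k$.}
\end{equation}
For $s\ge2$ this follows from Lemma~\ref{lem:components} and Proposition~\ref{prop:forms}. If $s=1$, then $(n,k)$ is $(1,0)$ or $(2,1)$. An array is then just a signature, and its defect is the dimension. Take $\gamma=1$. Applying (4) to $H^0(X_{\br'})$ gives $N(\br)\ge N(\br')$. The parity condition is admissibility if $n=1$, and is empty if $n=2$.

Put $m'_\sigma=\min(r'_\sigma,n-r'_\sigma)=n/2-|\mu(\br')_\sigma|$, and list these numbers as $m'_1\le\dots\le m'_d$. Define $m_1\le\dots\le m_d$ in the same way from $\br$; this list is the same for all $\gamma\br$. Given $k$, define $\ba'$ as follows. If $r'_\sigma\le n/2$, the column $\sigma$ consists of $m'_\sigma$ ones followed by zeros. Otherwise, take that same column and replace its $i$th entry $a$ by $n_i-a$. Then $\ba'$ has signature $\br'$ and defect $\sum_\sigma\min(k,m'_\sigma)$. On the other hand, every $k$-array of signature $\gamma\br$ has defect at most $\sum_i\min(k,m_i)$.

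Take $k=m'_j$. Then \eqref{eq:test} gives
$$m_1+\dots+m_j+(d-j)k\ \ge\ x(\ba)\ \ge\ x(\ba')=m'_1+\dots+m'_j+(d-j)k .$$
Hence $S_j(\mu(\gamma\br))\le S_j(\mu(\br'))$ for all $j$ and all $\gamma$.

Now take $k=m'_d$, and fix $\gamma$ and $\ba$ as in \eqref{eq:test}. Write $\mu(\gamma\br)=\sum_i\nu_i$, where $\nu_i=(a_{i,\sigma}-n_i/2)_\sigma$. The vectors $\nu_1,\dots,\nu_k$ have entries $0$ and $\pm1$, with $x(\ba)$ zeros in all. The rows $i>k$ of $\ba'$, centered in the same way, are all equal to one vector $\nu'$. Its entries are $\pm\frac12$, and $\nu'_\sigma\,\mu(\br')_\sigma\ge0$ for every $\sigma$. The parity condition says that $\nu_i\in W\nu'$ for $i>k$. By subadditivity,
$$T_\pm(\mu(\gamma\br))\ \le\ kd-\sum_\sigma m'_\sigma+(n-2k)\,T_\pm(\nu').$$

If the sign $\pm$ is that of $\prod_\sigma\nu'_\sigma$, then $T_\pm(\nu')=d/2$, and the right side is $S_d(\mu(\br'))$. For the other sign, $T_\pm(\nu')=d/2-1$, and the right side is
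$$S_d(\mu(\br'))-(n-2k)=S_d(\mu(\br'))-2\min_\sigma|\mu(\br')_\sigma| .$$
In both cases the right side equals $T_\pm(\mu(\br'))$. So all the inequalities \eqref{eq:ineq} hold. Since $\gamma\br$ is admissible, this proves (1).
\end{proof}

Under these conditions $\bH^j_{\br'}(U,M)$ is a direct summand of $\bH^j_\br(U,M)$, compatibly with Hecke operators, whenever $|M|$ is prime to $n!$. In particular, for $\ell>n$, every mod $\ell$ system of Hecke eigenvalues on $X_{\br',U}$ occurs on $X_{\br,U}$, at the same level and the same distance from the middle degree. In characteristic zero, (3) and Franke's theorem \cite{Fr} show that the finite part of any cohomological cusp form for $\CV_{\br'}$ is the finite part of an automorphic representation for $\CV_\br$.

\begin{corollary}\label{cor:iso}
The $G(\Af)$-modules $\bH^j_\br(\Ql)$ and $\bH^j_{\br'}(\Ql)$ are isomorphic for all $j$ if and only if $\mu(\gamma\br)\in W\mu(\br')$ for some $\gamma\in\Gamma$. In that case there is an invertible transfer, and
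$$H^j(X_{\br,U}(\CC),\ZZ)\cong H^j(X_{\br',U}(\CC),\ZZ)$$
as abelian groups, for all $j$ and $U$.
\end{corollary}

\begin{proof}
If the modules are isomorphic, apply Theorem~\ref{thm:main} in both directions. It shows that the two weights have the same Euclidean length. A point of the convex hull of $W\mu(\br')$ having this length is a vertex. Conversely, Theorem~\ref{thm:exist}(1) and Galois conjugation give an invertible transfer. The two finitely generated groups then have isomorphic $\ell$-adic completions for every $\ell$.
\end{proof}

Finally, we show that the integer in Theorem~\ref{thm:main}(2) cannot always be taken to be $1$.

\begin{proposition}\label{prop:small}
Let $\ell$ be a prime dividing $n$. Suppose that $F$ contains a primitive $\ell$th root of unity $\zeta$, that $d\ge3$, and that $\CV=F^n$ with the standard definite hermitian form. Put
$$\br'=(n,\dots,n),\qquad\br=(n-1,n-1,n,\dots,n),$$
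so that $\mu(\br)\preceq\mu(\br')$. If $\su$ is a transfer from $\br'$ to $\br$, and $\sv$ is a transfer back with $\sv\su=C\in\ZZ$, then $\ell$ divides $C$.
\end{proposition}

\begin{proof}
Write $F^n=F^\ell\otimes F^{n/\ell}$. Let $\tilde E$ be the group of isometries generated by $\operatorname{diag}(1,\zeta,\dots,\zeta^{\ell-1})$ and the cyclic shift, both acting on the first factor. Their commutator is the scalar $\zeta^{\pm1}$, which acts trivially on our moduli spaces. Choose levels $U_1\supset U_2\supset\cdots$, normalized by $\tilde E$ and with trivial intersection. Then $E=\tilde E/\langle\zeta\rangle\cong(\ZZ/\ell)^2$ acts on $X_k=X_{\br,U_k}(\CC)$. This is a compact complex manifold, since $\CV_\br$ is definite at some place. Let $N$ be its dimension. We use coefficients in $\FF_\ell$.

For large $k$ the group $E$ has no fixed point on $X_k$. Otherwise, by compactness, it would fix a point $(A,\lambda,\rho)$ at infinite level. Then $\tilde E$ would act $F$-linearly on $A$ up to isogeny. The scalar $\sigma(\zeta)$ would be a commutator on the $\sigma$-part of the Lie algebra. Taking determinants would give $\ell\mid r_\sigma$ for all $\sigma$, which is false.

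The finite sets $X_{\br',U_k}$, however, have compatible fixed points $x_k$, given by the identity coset. Let $y_k\in H^N(X_k)$ be the image under $\su$ of the characteristic function of $x_k$. Define $y_k'\in H^N(X_k)$ by $\int y\cup y'_k=\sv(y)(x_k)$ for all $y$. Both families are $E$-invariant and compatible with corestriction, and $\int y_k\cup y_k'=C$ in $\FF_\ell$.

By Scholze's vanishing theorem \cite[Corollary IV.2.2]{Sch}, $\varinjlim_kH^j(X_k)=0$ for $j>N$. Dually, the inverse limit of the $H^j(X_k)$ under corestriction is zero for $j<N$. Take the inverse limit of the spectral sequences for equivariant cohomology, whose terms are finite. It gives
$$\varprojlim_kH^N_E(X_k)=\big(\varprojlim_kH^N(X_k)\big)^E.$$
So $y_k$ and $y_k'$ lift to equivariant classes.

For large $k$, the localization theorem \cite[\S4]{Qu} shows that each class in $H_E^*(X_k)$ is killed by a product of Euler classes of nontrivial characters of $E$. Such a product is not a zero divisor in $H^*(E,\FF_\ell)$. Equivariant integration is $H^*(E,\FF_\ell)$-linear, so it vanishes identically. In degree $2N$ it agrees with ordinary integration. Hence $C=0$ in $\FF_\ell$.
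\end{proof}

\end{document}
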